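\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\ba}{\mathbb{A}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\PC}{\mathrm{PC}}

\begin{document}

\title[Equivariant $K$-theory of spherical varieties]
{Equivariant $K$-theory of spherical varieties: piecewise characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group. We determine, over
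$\bz$, the $G$-equivariant $K$-ring of every smooth spherical
$G$-variety $X$. A class is the same thing as an equivariant family of
virtual characters of the stabilizers whose value at each semisimple
element $s$ is locally constant on $X^s$. The variety need not be
complete or toroidal, and the stabilizers need not be connected. We show
that this description characterizes spherical homogeneous spaces, and we
extend it to singular spherical varieties in operational form. As an
application we obtain the equivariant and ordinary $K$-rings of all
complete symmetric varieties. We also show by examples that an earlier
description of the ordinary $K$-ring of a regular group compactification
needs correction.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $G$ is a connected reductive algebraic group over $\bc$,
with a Borel subgroup $B$, a maximal torus $T\subset B$ and Weyl group
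$W$. Varieties are separated and irreducible. A normal $G$-variety is
{\it spherical} if it has a dense $B$-orbit. It then has finitely many
$B$-orbits \cite{br86}, and so finitely many $G$-orbits. Toric
varieties, flag varieties, complete symmetric varieties and equivariant
embeddings of reductive groups are spherical.

The equivariant $K$-ring has been computed for several of these
families. Vezzosi and Vistoli \cite{vv} treated smooth toric varieties.
Anderson and Payne \cite{ap} identified the operational $K$-ring of any
toric variety with the ring of piecewise exponential functions on its
fan. Uma studied regular compactifications of reductive groups
\cite{u1,u2} and complete symmetric varieties of minimal rank \cite{u3},
and Tchoudjem and Uma \cite{tu} studied cellular toroidal group
embeddings.

For general spherical varieties there are descriptions by congruences at
the $T$-fixed points. They are due to Banerjee and Can \cite{bc} in the
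smooth projective case, and to Anderson, Gonzales and Payne \cite{agp}
for the operational $T$-equivariant ring in the complete case. These
depend on completeness, since a spherical variety may have no $T$-fixed
point.

Our aim is one formula, valid over $\bz$ for all spherical varieties. It
uses the following nonabelian version of piecewise exponential
functions. We write $G_x$ for the stabilizer of $x$ and $R(G_x)$ for its
representation ring, and we regard elements of $R(G_x)$ as functions on
$G_x$ by taking characters.

\begin{definition}\label{pc}
An {\it equivariant family} on a $G$-variety $X$ is a collection
$f=(f_x)_{x\in X}$, with $f_x\in R(G_x)$, such that
$f_{gx}(ghg^{-1})=f_x(h)$ for all $g\in G$ and $h\in G_x$. It is a
{\it piecewise character} if, for every semisimple $s\in G$, the
function $x\mapsto f_x(s)$ is constant on each connected component of
the fixed locus $X^s$. Piecewise characters form a ring $\PC_G(X)$ under
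pointwise operations.
\end{definition}

An equivariant family amounts to one virtual character for each orbit.
The fibres of an equivariant vector bundle form a piecewise character,
because the eigenspaces of $s$ form vector bundles on $X^s$. We thus get
a homomorphism of $R(G)$-algebras
\[
\rho_X:K_G(X)\longrightarrow \PC_G(X).
\]

Our main result, Theorem \ref{main}, is that {\it $\rho_X$ is an
isomorphism for every smooth spherical variety $X$}. The theorem also
replaces the conditions in Definition \ref{pc} by finitely many
identities between restrictions of characters. Theorem \ref{converse} is
a converse: every homogeneous space that is not spherical has a smooth
projective embedding for which $\rho_X$ is not injective. In Section 2.2
we write out the identities for regular embeddings, and then for
complete symmetric varieties of arbitrary rank (Theorem \ref{symm}).

Section 3 concerns the ordinary $K$-ring. There we also give
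counterexamples to the descriptions of this ring in \cite[Section 3]{u2}.
Section 4 is an appendix which extends the main theorem to singular
varieties (Theorem \ref{singular}). In the singular case we compute an
operational ring, and we make no claim about the Grothendieck ring of
vector bundles.

Several ideas are borrowed. Gluing along strata whose Euler classes are
not zero divisors goes back to Atiyah and Bott \cite{ab}, and is the
method of \cite{vv} for diagonalizable groups. Bifet, De Concini and
Procesi \cite{bdp} described the rational equivariant cohomology of
regular embeddings orbit by orbit, and Littelmann and Procesi \cite{lp}
made this explicit for complete symmetric varieties. Section 2.2 is an
integral $K$-theoretic counterpart of their results. Definition \ref{pc}
is also close to the point of view of Hausel and Rychlewicz, who compare
equivariant cohomology and complexified $K$-theory with functions on
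zero schemes and fixed point schemes (see \cite{ry1,ry2}).

The step that gives an integral result for arbitrary stabilizers is
Proposition \ref{divide}. It says that divisibility by the Euler class
of an orbit can be tested on character values. We prove it by applying
the injectivity of $\rho$ to a second spherical variety, the normal
bundle of the orbit with its zero section removed.

\subsection{Preliminaries on $K$-theory}

Let $H$ be a linear algebraic group. The ring $R(H)$ is free abelian on
the simple $H$-modules, and taking characters embeds it in $\bc[H]$. A
character has the same value at an element and at its semisimple part.
So an element of $R(H)$ that vanishes on all semisimple elements is
zero.

Reductive subgroups are allowed to be disconnected. By \cite{mo}, $H$
has a Levi subgroup, and every semisimple element of $H$ is conjugate
into it. If a reductive group $M$ acts on a smooth variety $X$, then
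$X^M$ is smooth, with tangent space $(T_xX)^M$ at $x$ \cite{iv}.

For a smooth $G$-variety $X$, let $K^G_n(X)$ be the $K$-groups of
equivariant coherent sheaves, or equivalently of equivariant vector
bundles. We put $K_G(X)=K_0^G(X)$. We use the following standard facts
(see \cite{th} and \cite{vv}).

\begin{enumerate}
\item[(K1)] Equivariant sheaves on $G/H$ correspond to $H$-modules. By
d\'evissage, $K_n^G(G/H)=R(H)\otimes K_n(\bc)$.
\item[(K2)] Pull-back to the total space of an equivariant vector bundle
is an isomorphism.
\item[(K3)] Let $i:Z\to X$ be a smooth closed $G$-stable subvariety with
complement $U$. There is a long exact sequence
\[
\cdots\to K_1^G(U)\to K_G(Z)\xrightarrow{i_*}K_G(X)\to K_G(U)\to 0.
\]
Moreover $i^*i_*$ is multiplication by $\sum_k(-1)^k[\Lambda^kN^\vee]$,
where $N$ is the normal bundle of $Z$.
\end{enumerate}

\section{Equivariant $K$-theory of smooth spherical varieties}

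Let $X$ be a smooth spherical $G$-variety. To an orbit $Z=Gz$ we attach
\[
H=G_z,\qquad V=T_zX/T_zZ,\qquad
e_Z=\sum_k(-1)^k[\Lambda^kV^\vee]\in R(H).
\]
The normal bundle of $Z$ is $N=G\times^HV$, with projection $p:N\to Z$.
Let $X_Z$ be the union of the orbits whose closure contains $Z$. It is
open in $X$, and $Z$ is closed in it.

The next lemma is known to specialists. We include its proof because the
whole argument rests on it.

\begin{lemma}\label{normal}
The $G$-variety $N$ is spherical. In particular, $H$ has finitely many
orbits on $V$.
\end{lemma}

\begin{proof}
By Sumihiro's theorem \cite{su}, after shrinking $X$ to a $G$-stable
neighbourhood of $Z$ we may embed it equivariantly in the projective
space of a $G$-module. Let $R=\bigoplus_n R_n$ be the homogeneous
coordinate ring of its closure. The ratio of two $B$-eigenvectors of the
same weight in $R_n$ is a $B$-invariant rational function on $X$, hence
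is constant. So each $G$-module $R_n$ is multiplicity free.

Filter $R_n$ by order of vanishing along $Z$, and let $R'_n$ be the
associated graded module. It is isomorphic to $R_n$, so it too is
multiplicity free. Taking initial forms embeds $R'_n$ in
$H^0(N,p^*\co(n))$, compatibly with products.

The ratios $a/b$, with $a,b\in R'_n$ for some $n$ and $b\ne0$, form a
subfield of $\bc(N)$. Every element of the local ring $\co_{X,Z}$ is a
ratio of two elements of some $R_n$. Hence this subfield contains the
initial forms of all elements of $\co_{X,Z}$. These generate $\bc(N)$,
so the subfield is all of $\bc(N)$.

Now let $\varphi\in\bc(N)$ be $B$-invariant. For some $n$ the space
$\{b\in R'_n:\varphi b\in R'_n\}$ is nonzero. It is $B$-stable, so it
contains a $B$-eigenvector $b$. Then $\varphi b$ is zero or an
eigenvector of the same weight, and therefore $\varphi$ is constant. By
Rosenlicht's theorem, $B$ has a dense orbit on $N$. The last assertion
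follows because the $G$-orbits on $N$ correspond to the $H$-orbits on
$V$.
\end{proof}

\begin{lemma}\label{euler}
The element $e_Z$ is not a zero divisor in $R(H)$.
\end{lemma}

\begin{proof}
Consider $I=\{(h,v)\in H\times V: hv=v\}$. The part of $I$ over an orbit
$Hv$ has dimension $\dim Hv+\dim H_v=\dim H$. By Lemma \ref{normal} it
follows that $\dim I=\dim H$.

The character of $e_Z$ is $h\mapsto\det(1-h^{-1}|V)$. If it vanished on
a whole connected component of $H$, then all fibres of $I$ over that
component would have positive dimension, giving $\dim I>\dim H$. So it
is nonzero on a dense subset of $H$. Hence it is not a zero divisor in
$\bc[H]$, nor in the subring $R(H)$.
\end{proof}

\begin{proposition}\label{inject}
For every smooth spherical variety $X$, the map $\rho_X$ is injective.
\end{proposition}

\begin{proof}
We use induction on the number of orbits. For one orbit this is (K1).
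Otherwise let $Z$ be a closed orbit, so that $U=X\setminus Z$ is smooth
and spherical. Suppose that $\rho_X(\xi)=0$. Then $\xi|_U=0$ by
induction, and (K3) gives $\xi=i_*a$ with $a\in R(H)$. The fibre of
$\xi$ at $z$ is $e_Za$. Thus $e_Za=0$, and $a=0$ by Lemma \ref{euler}.
\end{proof}

\begin{proposition}\label{divide}
Suppose that $f\in R(H)$ vanishes at every semisimple $h\in H$ that
fixes a nonzero vector of $V$. Then $f\in e_ZR(H)$.
\end{proposition}

\begin{proof}
We may assume $V\neq0$. Put $N^\circ=G\times^H(V\setminus\{0\})$. By
(K2) and (K3), pull-back from $Z$ induces an isomorphism
\[
R(H)/e_ZR(H)\simeq K_G(N^\circ).
\]
Let $\xi\in K_G(N^\circ)$ be the image of $f$. Its fibre at a point
$v\in V\setminus\{0\}$ is the restriction of $f$ to $H_v$. This
restriction vanishes on semisimple elements, so it is zero. Thus
$\rho_{N^\circ}(\xi)=0$.

By Lemma \ref{normal}, $N^\circ$ is a smooth spherical variety.
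Proposition \ref{inject} applies to it and gives $\xi=0$.
\end{proof}

We now set up the finite list of identities. A {\it test system} at $z$
is a finite set of pairs $(M,y)$, where $M\subset H$ is a reductive
subgroup and $y\in X_Z\setminus Z$, with the following two properties.

\begin{enumerate}
\item[(T1)] For each pair, $y$ and $z$ lie in the same connected
component of $(X_Z)^M$.
\item[(T2)] Every semisimple element of $H$ that fixes a nonzero vector
of $V$ is $H$-conjugate into one of the groups $M$.
\end{enumerate}

Test systems exist. Choose one vector $v$ in each of the finitely many
nonzero $H$-orbits in $V$, and let $M$ be a Levi subgroup of $H_v$.
These groups satisfy (T2). Since $M$ is reductive, $(T_zX)^M$ maps onto
$V^M\neq0$. Hence the component of $(X_Z)^M$ through $z$ is not
contained in $Z$, and we may take for $y$ any of its points outside $Z$.

\begin{theorem}\label{main}
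Let $X$ be a smooth spherical $G$-variety. Then
\[
\rho_X:K_G(X)\longrightarrow\PC_G(X)
\]
is an isomorphism of $R(G)$-algebras.

Further, choose a point $z$ in each orbit and a test system at $z$. An
equivariant family $f$ is a piecewise character if and only if
\begin{equation}\label{test}
f_z|_M=f_y|_M\quad\text{in }R(M)
\end{equation}
for each chosen $z$ and each pair $(M,y)$ in its test system.
\end{theorem}

\begin{proof}
A piecewise character satisfies (\ref{test}). Indeed, if $s\in M$ is
semisimple, then $y$ and $z$ lie in the same component of $X^s$ by (T1),
so the two sides agree at $s$. In view of Proposition \ref{inject}, it
remains to show that an equivariant family $f$ satisfying (\ref{test})
lies in the image of $\rho_X$.

We again use induction on the number of orbits, the case of one orbit
being (K1). Let $Z=Gz$ be a closed orbit and $U=X\setminus Z$. For any
other orbit $Z'$ we have $X_{Z'}\subset U$. So the test systems of the
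other orbits are test systems in $U$, and by induction $f|_U$ comes from
$K_G(U)$. By (K3) the corresponding class extends to $X$. Subtracting
the family of an extension, we may assume that $f_x=0$ for all $x\in U$.

Now (\ref{test}) says that $f_z$ vanishes on each group $M$ in the test
system at $z$. By (T2) and Proposition \ref{divide}, $f_z=e_Za$ for some
$a\in R(H)$. The class $i_*a$ restricts to zero on $U$ and has fibre
$e_Za$ at $z$. Therefore $f=\rho_X(i_*a)$.
\end{proof}

The higher $K$-groups follow formally.

\begin{corollary}\label{higher}
The ring $K_G(X)$ is reduced, and it is free as an abelian group. For
all $n\geq0$, multiplication gives an isomorphism
\[
\PC_G(X)\otimes_{\bz}K_n(\bc)\simeq K_n^G(X).
\]
\end{corollary}

\begin{proof}
The ring $\PC_G(X)$ is reduced because it consists of functions. For a
closed orbit $Z$ with complement $U$, Lemma \ref{euler} and (K3) give an
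exact sequence
\[
0\to R(H)\to K_G(X)\to K_G(U)\to0 .
\]
By induction its terms are free abelian, so it stays exact after
tensoring with $K_n(\bc)$. The product map is bijective for $Z$ by (K1),
and for $U$ by induction. Hence $K_n^G(X)\to K_n^G(U)$ is onto for all
$n$, and the long sequence in (K3) breaks into short exact sequences.
The five lemma completes the proof.
\end{proof}

\subsection{A characterization of spherical homogeneous spaces}

In Theorem \ref{main} it is not enough to assume that there are finitely
many $G$-orbits. For example, let $G=SL_2$ and let $H$ be a maximal
unipotent subgroup. Then $X=G\times^H\bp^1$ has two orbits, and
$K_G(X)\simeq\bz^2$, whereas $\PC_G(X)=\bz$. The next result shows that
sphericity is the right hypothesis.

\begin{theorem}\label{converse}
A homogeneous space $Y$ of $G$ is spherical if and only if $\rho_X$ is
injective for every smooth projective $G$-variety $X$ containing $Y$ as
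an open orbit.
\end{theorem}

\begin{proof}
One direction is Proposition \ref{inject}. Suppose that $Y$ is not
spherical. We first construct an embedding $X$ for which $X^T$ is
infinite.

Embed $Y$ equivariantly in a projective space $\bp$, and let $R$ be the
homogeneous coordinate ring of its closure. There is a nonconstant
$B$-invariant rational function $\varphi$ on $Y$. As in the proof of
Lemma \ref{normal}, we can write $\varphi=a/b$, where $a,b\in R_n$ are
$B$-eigenvectors of the same weight. They generate a submodule
$E\otimes\bc^2$ with $E$ simple. This submodule has no base point on the
homogeneous space $Y$, so it defines an equivariant morphism
$\psi:Y\to\bp(E^\vee\otimes\bc^2)$.

Let $w\in E^\vee$ be a lowest weight vector. If $(a(y),b(y))\neq0$, then
a suitable one-parameter subgroup of $T$ moves $\psi(y)$ to the limit
$[w\otimes(a(y),b(y))]$. These limits are $T$-fixed, and there are
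infinitely many of them because $\varphi$ is not constant.

Let $X$ be a projective equivariant resolution of the closure of the
graph of $\psi$ in $\bp\times\bp(E^\vee\otimes\bc^2)$. By Borel's fixed
point theorem, each of the limits above lifts to a point of $X^T$. So
$X^T$ is infinite, and it contains a complete curve. Let $C$ be the
normalization of that curve.

Choose an ample $G$-linearized line bundle $L$ on $X$. Let $S$ be the
set of weights of its fibres at points of $X^T$. This set is finite and
$W$-stable. Hence $P(u)=\prod_{\chi\in S}(u-e^\chi)$ has coefficients in
$R(T)^W=R(G)$. Put $\xi=P([L])\in K_G(X)$.

The fibre of $\xi$ at each point of $X^T$ vanishes on $T$. For $s\in T$,
every component of $X^s$ is projective and $T$-stable, so it meets
$X^T$. Since every semisimple element of $G$ is conjugate into $T$, we
get $\rho_X(\xi)=0$.

On the other hand, rank and degree define a ring homomorphism
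$K_T(C)\to R(T)[\varepsilon]/(\varepsilon^2)$. It sends the pull-back of
$[L]$ to $e^\chi(1+d\varepsilon)$, where $\chi\in S$ and $d>0$. So it
sends the pull-back of $\xi$ to $d\,e^\chi P'(e^\chi)\varepsilon$. This
is nonzero because the roots of $P$ are distinct. Thus $\xi\neq0$.
\end{proof}

\subsection{Regular embeddings and complete symmetric varieties}

Suppose that the spherical variety $X$ is regular in the sense of
\cite{bdp}. The complement of the open orbit is then a union of smooth
$G$-stable divisors $D_i$ with normal crossings. The orbit closures are
the nonempty intersections $\bigcap_{i\in\sigma}D_i$. Let $O_\sigma$ be
the orbit corresponding to $\sigma$, let $z_\sigma\in O_\sigma$, and let
$H_\sigma$ be its stabilizer. The normal space at $z_\sigma$ is a sum of
characters $\chi_i$ of $H_\sigma$, one for each $i\in\sigma$.

Let $M_{\sigma,i}$ be a Levi subgroup of $\ker\chi_i$. The variety
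$O_\sigma\cup O_{\sigma\setminus i}$ is smooth, and $M_{\sigma,i}$ acts
trivially on the normal line to $O_\sigma$ in it. So the component of
its $M_{\sigma,i}$-fixed locus through $z_\sigma$ contains a point
$y_{\sigma,i}\in O_{\sigma\setminus i}$. Moving this point to
$z_{\sigma\setminus i}$ by an element of $G$ gives an embedding
$\iota_{\sigma,i}:M_{\sigma,i}\to H_{\sigma\setminus i}$.

\begin{corollary}\label{regular}
For a regular spherical variety $X$, the ring $K_G(X)$ is the subring of
$\prod_\sigma R(H_\sigma)$ formed by the tuples $(f_\sigma)$ such that
\[
f_\sigma|_{M_{\sigma,i}}=\iota_{\sigma,i}^*f_{\sigma\setminus i}
\qquad\text{for all $\sigma$ and all $i\in\sigma$.}
\]
\end{corollary}

\begin{proof}
An element of $H_\sigma$ fixes a nonzero normal vector exactly when it
lies in some $\ker\chi_i$. So the pairs $(M_{\sigma,i},y_{\sigma,i})$
form a test system at $z_\sigma$, and Theorem \ref{main} applies.
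\end{proof}

Now let $\theta$ be an involution of the adjoint group $G_{ad}$. Let $X$
be the wonderful compactification of $G_{ad}/G_{ad}^\theta$, with base
point $x$. Choose a torus $A\subset G_{ad}$ that is maximal among those
on which $\theta$ acts by inversion. The simple restricted roots
$\beta_1,\ldots,\beta_r$ form a basis of its character group. For
$I\subseteq\{1,\ldots,r\}$ put
\[
A_I=\bigcap_{i\in I}\ker\beta_i,\qquad L_I=Z_{G_{ad}}(A_I),\qquad
K_I=L_I^\theta .
\]
For $I\subseteq J$, let $M_{I,J}$ be the inverse image of $K_IA_J$ in
$G$. It is a reductive subgroup of both $M_{I,I}$ and $M_{J,J}$.

We recall the structure of $X$ from \cite{dp}. The closure of $Ax$
contains an open subset $\ba^r$ in which $ax$ has coordinates
$t_i=\beta_i(a)^{-2}$. This subset meets the boundary divisors
transversally along the coordinate hyperplanes. Let $x_I$ be the point
with $t_i=1$ for $i\in I$ and $t_i=0$ otherwise. The $x_I$ represent the
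orbits. The stabilizer of $x_I$ in $G_{ad}$ has the Levi subgroup
\begin{equation}\label{levi}
\{l\in L_I:\ l^{-1}\theta(l)\text{ is central in }L_I\}.
\end{equation}

\begin{theorem}\label{symm}
For the complete symmetric variety $X$ we have
\[
K_G(X)\simeq\Big\{(f_I)\in\prod_IR(M_{I,I})\ :\
f_I|_{M_{I,J}}=f_J|_{M_{I,J}}\ \text{ whenever }I\subseteq J\Big\}.
\]
It suffices to impose the conditions with $|J\setminus I|=1$.
\end{theorem}

\begin{proof}
We first check that the group (\ref{levi}) equals $K_IA_I$. It clearly
contains $K_IA_I$. Conversely, suppose that $c=l^{-1}\theta(l)$ is
central in $L_I$. By \cite[Theorem 7.5]{ri}, a semisimple element of
this form is conjugate in $L_I$ to an element of $A$. Hence $c\in A$,
and then $c\in A_I$ because $c$ is central. As $A_I$ is a torus, we can
write $c=b^{-2}$ with $b\in A_I$. Then $\theta(lb^{-1})=lb^{-1}$, so
$l\in K_IA_I$.

Let $j\notin I$ and $J=I\cup\{j\}$. Let $\ell\subset\ba^r$ be the line
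through $x_I$ and $x_J$. It lies in the closure of $A_Ix$. The group
$K_I$ fixes $x$ and commutes with $A_I$, so it fixes $\ell$ pointwise.
Thus the normal character $\chi_j$ at $x_I$ is trivial on $K_I$ and
equals $\beta_j^{-2}$ on $A_I$.

The elements of order two in $A$ belong to $K_I$. It follows that the
kernel of $\chi_j$ on $K_IA_I$ is $K_IA_J$. This group fixes $\ell$
pointwise. So the pairs $(M_{I,J},x_J)$ with $|J\setminus I|=1$ form a
test system at $x_I$, and Theorem \ref{main} applies. The conditions for
general $I\subseteq J$ follow from these, since
$M_{I,J}\subseteq M_{I',J'}$ whenever
$I\subseteq I'\subseteq J'\subseteq J$.
\end{proof}

\begin{example}
Let $X$ be the variety of complete quadrics in $\bp^{n-1}$, with
$G=GL_n$. The orbits correspond to the compositions
$c=(n_1,\ldots,n_k)$ of $n$. Write $GO_m$ for the group of orthogonal
similitudes. An element of $K_G(X)$ is a collection
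\[
f_c\in R(GO_{n_1}\times\cdots\times GO_{n_k})
\]
subject to the following rule. If $c'$ is obtained from $c$ by merging
two adjacent parts, then $f_c$ and $f_{c'}$ agree on the subgroup where
those two blocks have the same similitude factor.
\end{example}

\section{Ordinary $K$-ring of a smooth spherical variety}

Let $\tG\to G$ be a finite central cover, where $\tG$ is the product of
a torus and a simply connected semisimple group. Let
$\pi_1,\ldots,\pi_l\in R(\tG)$ consist of a basis of the character group
of that torus, together with the fundamental characters of the
semisimple factor. Each $\pi_i$ defines a piecewise character by
restriction to the stabilizers.

\begin{theorem}\label{ordinary}
For a smooth quasi-projective spherical $G$-variety $X$, there is a ring
isomorphism
\[
K(X)\simeq\PC_{\tG}(X)\big/\big(\pi_1-\pi_1(1),\ldots,\pi_l-\pi_l(1)\big).
\]
\end{theorem}

\begin{proof}
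By Merkurjev's comparison theorem \cite{mer}, the forgetful map induces
an isomorphism $\bz\otimes_{R(\tG)}K_{\tG}(X)\simeq K(X)$. The elements
$\pi_i-\pi_i(1)$ generate the augmentation ideal of $R(\tG)$. Since $X$
is spherical for $\tG$, the result follows from Theorem \ref{main}.
\end{proof}

Together with Theorem \ref{symm}, this determines the ordinary $K$-ring
of every complete symmetric variety.

\subsection{Relation with the $K$-ring of the wonderful compactification}

Let $X$ be a projective regular compactification of a reductive group,
and let $Y$ be the wonderful compactification of its adjoint group. In
\cite[Section 3]{u2} the ring $K(X)$ is described in terms of toric
bundles. The following examples show that those descriptions do not hold
as stated. The numbering refers to the arXiv version.

\begin{example}
For $PGL_2$ we have $X=Y=\bp^3$. According to \cite[Theorem 3.1]{u2},
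the subring of $K(X)$ generated by line bundles is isomorphic to
$K(\bp^1)$, which has rank $2$. In fact this subring is all of
$K(\bp^3)$, which has rank $4$.
\end{example}

\begin{example}
For $PGL_2\times PGL_2$ we have $Y=\bp^3\times\bp^3$. Its closed orbit
is $Z=Q\times Q$, where $Q$ is a smooth quadric surface. Let $X$ be the
blow-up of $Y$ along $Z$. Its fan divides the positive chamber into two
maximal cones. The presentation in
\cite[Theorem 3.3 and Corollary 3.4]{u2} therefore makes $K(X)$ a free
$K(Y)$-module of rank $2$.

However, the blow-up formula gives $K(X)\simeq K(Y)\oplus K(Z)$ as
$K(Y)$-modules. Put $\eta=1-[\co(-1,0)]$. Multiplication by $\eta^3$ has
rank $4$ on $K(Y)$ and is zero on $K(Z)$. So it has rank $4$ on $K(X)$,
whereas it has rank $8$ on a free module of rank $2$.
\end{example}

\section{Appendix}

\subsection{An operational $K$-ring}

Let $X$ be a reduced separated $G$-scheme of finite type. We define
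\[
\hK_G(X)=\varprojlim_{Y\to X}K_G(Y),
\]
where the limit runs over all equivariant morphisms from smooth
$G$-varieties. An element $\xi$ thus assigns to each such $Y\to X$ a
class $\xi_Y\in K_G(Y)$, compatibly with pull-backs over $X$. Every
equivariant vector bundle on $X$ gives such an element. If $X$ is
smooth, then $\hK_G(X)=K_G(X)$.

We need three facts.

\begin{enumerate}
\item[(A1)] Resolution of singularities and principalization of ideals
can be done equivariantly \cite[Chapter 3]{ko}.
\item[(A2)] If $q:Y'\to Y$ is a proper birational equivariant morphism
of smooth varieties, then $q^*$ is injective on $K_G$. This holds
because $Rq_*\co_{Y'}=\co_Y$.
\item[(A3)] If moreover $q$ is the blow-up of a smooth $G$-stable
subvariety $C$, with exceptional divisor $D$, then
$K_G(Y)=K_G(Y')\times_{K_G(D)}K_G(C)$. This follows from (A2) and
descent for regular blow-ups \cite{kr}.
\end{enumerate}

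Let $S$ be the singular locus of $X$. Choose a resolution $\pi:\tX\to X$
that is a composite of blow-ups along $G$-stable centres lying over $S$.
Put $E=\pi^{-1}(S)$, and give $S$ and $E$ their reduced structures. The
next lemma is the analogue for $\hK_G$ of Kimura's exact sequence
\cite{ki}; compare \cite{ap}.

\begin{lemma}\label{descent}
We have $\hK_G(X)=\hK_G(\tX)\times_{\hK_G(E)}\hK_G(S)$.
\end{lemma}

\begin{proof}
Let $(a,b)$ belong to the right hand side, and let $Y\to X$ be an
equivariant morphism from a smooth variety. Call a class in $K_G(Y)$
{\it good} if, for every equivariant $Y'\to Y$ with $Y'$ a smooth
variety, its pull-back to $Y'$ satisfies two conditions:
\begin{enumerate}
\item[(i)] it equals $b_{Y'}$ if $Y'$ maps into $S$;
\item[(ii)] it equals $a_{Y'}$ for every equivariant lift $Y'\to\tX$ of
$Y'\to X$.
\end{enumerate}
Pull-backs of good classes are good. An element of $\hK_G(X)$ restricts
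to $(a,b)$ exactly when all its components are good. So it suffices to
show that every $Y$ carries a unique good class.

If $Y'$ maps into $S$, then any lift lands in $E$, and so (i) implies
(ii). In particular, if $Y$ maps into $S$, then $b_Y$ is the unique good
class on $Y$.

Otherwise, (A1) gives a sequence $Y_m\to\cdots\to Y_0=Y$ of blow-ups
along smooth irreducible $G$-stable centres over $S$, such that
$Y_m\to X$ lifts to $\tX$. Uniqueness follows from (A2).

For existence, we first note that $\xi_m=a_{Y_m}$ is good. Indeed, if
$Y'\to Y_m$ maps into $S$, then (i) holds because $a$ and $b$ agree on
$E$. If it does not map into $S$, then its lift to $\tX$ is unique, and
(ii) holds.

Suppose that $\xi_{k+1}\in K_G(Y_{k+1})$ is good. Let $C\subset Y_k$ be
the centre of the blow-up and $D$ its exceptional divisor. Then
$\xi_{k+1}|_D=b_D$ is the pull-back of $b_C$. By (A3) there is a class
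$\xi_k\in K_G(Y_k)$ that pulls back to $\xi_{k+1}$ and restricts to
$b_C$.

To see that $\xi_k$ is good, consider $Y'\to Y_k$. If it maps into $C$,
then (i) holds, and hence so does (ii). If not, (A1) gives a proper
birational $Y''\to Y'$ with $Y''$ smooth and mapping to $Y_{k+1}$. The
required equalities hold on $Y''$, so they hold on $Y'$ by (A2).
Descending induction now produces a good class on $Y$.
\end{proof}

\subsection{Singular spherical varieties}

Definition \ref{pc} makes sense for any reduced $G$-scheme $X$. Since
orbits are smooth, evaluating an element of $\hK_G(X)$ on the orbits
gives an equivariant family.

\begin{theorem}\label{singular}
Let $X$ be a reduced separated $G$-scheme of finite type with finitely
many $B$-orbits, for example any spherical variety. Then evaluation on
the orbits is a ring isomorphism $\hK_G(X)\simeq\PC_G(X)$.
\end{theorem}

\begin{proof}
If $X$ is smooth, it is a disjoint union of smooth spherical varieties,
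and this is Theorem \ref{main}. In general we use induction on $\dim X$,
with $\tX$, $S$ and $E$ as above.

Each component of $\tX$ has a dense $B$-orbit, so $\tX$ has finitely
many $B$-orbits. Hence so do $E$ and $S$, and both have smaller
dimension than $X$. The theorem therefore holds for $\tX$, $S$ and $E$.
By Lemma \ref{descent}, it remains to prove that
\[
\PC_G(X)=\PC_G(\tX)\times_{\PC_G(E)}\PC_G(S).
\]

Since $\pi$ is an isomorphism over $X\setminus S$, an element of the
right hand side comes from a unique equivariant family $f$ on $X$. Let
$s\in G$ be semisimple. We have $X^s=S^s\cup\pi(\tX^s)$. So $X^s$ is
covered by the components of $S^s$ and the images of the components of
$\tX^s$. These are finitely many closed sets, and $x\mapsto f_x(s)$ is
constant on each of them. It is therefore constant on each connected
component of $X^s$, and $f\in\PC_G(X)$.
\end{proof}

\begin{remark}
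Let $X$ be a toric variety and $G=T$. Write $T_\sigma$ for the
stabilizer of the orbit attached to a cone $\sigma$. A piecewise
character is then a collection $f_\sigma\in R(T_\sigma)$ that is
compatible with restriction to faces. This is a piecewise exponential
function on the fan. So in this case $\hK_T(X)$ is the operational
$K$-ring computed in \cite{ap}.
\end{remark}

\end{document}
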